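# The heat invariants are the only audible curvature integrals in high dimensions

Claude

*Autonomous unpublished manuscript*

## Introduction

A quantity attached to closed Riemannian manifolds is called *audible* if it is determined by the spectrum of the Laplacian on functions. The basic examples are the heat invariants $a_k$, defined on an $n$-manifold by
$$\operatorname{tr}e^{-t\Delta}\sim(4\pi t)^{-n/2}\sum_{k\ge0}a_kt^k .$$
Thus $a_0$ is the volume, $a_1=\frac16\int\operatorname{scal}$, and $a_2=\frac1{360}\int(5\operatorname{scal}^2-2|\operatorname{Ric}|^2+2|R|^2)$.

More generally, a *curvature integral of order $2k$* is a functional $I(g)=\int Q(g)\,dv_g$, where $Q$ is a linear combination of complete contractions of tensors $\nabla^{j_1}R\otimes\dots\otimes\nabla^{j_l}R$ with $\sum(j_i+2)=2k$. A sum of curvature integrals of orders $0,2,\dots,2k$ has *order at most $2k$*. By Weyl's theorem, every $O(n)$-invariant polynomial in the curvature and its covariant derivatives is a sum of such integrands. A contraction makes sense in all dimensions, and we identify two curvature integrals if they agree on all closed manifolds. The heat invariant $a_k$ is a curvature integral of order $2k$ [Gi1].

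It is natural to ask whether any other curvature integral is audible. Sunada's method [Su] gives no information, since it produces manifolds with a common finite Riemannian cover. Isospectral manifolds with different local geometry were discovered by Szabó [Sz] and Gordon [G1]. Gordon and Wilson [GW] constructed continuous families of them, with boundary, and proved that the eigenvalues of the Ricci tensor are inaudible. The maximum of the scalar curvature [GGSWW] and its constancy [GSz] were later shown to be inaudible as well. Schueth [S1, S2] proved that none of the three summands of $a_2$ is audible by itself, and Arias-Marco and Schueth [AS] did the same for the summands of $a_3$.

These results treat individual invariants by computing them on examples. To our knowledge, no description of all audible curvature integrals has been available. We give one for every order, when the dimension is large compared with the order.

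**Theorem 0.1.** *Let $I$ be a curvature integral of order at most $2k$, and let $n\ge2k+10$. The following are equivalent:*

(a) *$I$ takes equal values on any two isospectral closed $n$-manifolds;*

(b) *$I$ is constant along every smooth isospectral deformation of metrics on $S^n$;*

(c) *$I$ is a linear combination of $a_0,\dots,a_k$.*

The remaining curvature integrals can even be varied independently of one another while the whole spectrum stays fixed.

**Theorem 0.2.** *Let $I_1,\dots,I_q$ be curvature integrals of order at most $2k$ which are linearly independent modulo the heat invariants, and let $n\ge2k+4q+6$. Every $C^\infty$ neighborhood of the round metric on $S^n$ contains a smooth family of isospectral metrics $g_\tau$, parametrized by a ball in $\mathbf R^q$, such that*
$$\tau\mapsto\big(I_1(g_\tau),\dots,I_q(g_\tau)\big)$$
*is a diffeomorphism onto an open subset of $\mathbf R^q$.*

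In particular, the spectrum and $I_1,\dots,I_{q-1}$ together do not determine $I_q$.

The argument is arranged as follows.

In §1 we use the torus method of Gordon and Schueth to build isospectral deformations out of an arbitrary torus-invariant metric and two arbitrary 1-forms. The freedom in these data forces the second variation of an audible integral to satisfy an *exchange identity*.

In §2 we associate a polynomial to the first nonvanishing variation, say the $m$-th, of a curvature integral at a flat metric. The exchange identity then leads to an algebraic problem:

**(P)** Find the gauge-invariant polynomials annihilated by the $2\times2$ minors of a certain matrix of constant coefficient differential operators with $m$ rows.

For $m=2$ there is at most one solution in each order, up to a scalar.

In §3 we show that (P) has no nonzero solution for $m\ge3$. This is the main step.

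In §4 we deduce the theorems and discuss examples. The Appendix contains a computation used in §2.

Encoding local functionals by polynomials is the symbolic method of Gel'fand and Dikii [GD]. The degeneration used in §3, in which one momentum tends to zero, is modeled on the soft limits of scattering theory [W].

## §1 Isospectral Deformations and the Exchange Identity

**Notation 1.1.** (i) For a metric $G$ and compactly supported symmetric 2-tensors $h_j$, let $D^mI_G(h_1,\dots,h_m)$ be the mixed derivative of $I(G+\sum t_jh_j)$ at $t=0$. This makes sense on noncompact manifolds, since the integrand changes only on a compact set. For 1-forms we write $\alpha\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$.

(ii) Let $T=\mathbf R^2/2\pi\mathbf Z^2$ act on a manifold, with generating vector fields $K_1,K_2$. A 1-form is *basic* if it is $T$-invariant and vanishes on $K_1$ and $K_2$. Given a $T$-invariant metric $G$ and a pair $\omega=(\omega_1,\omega_2)$ of basic forms, let $G[\omega]$ be the pullback of $G$ by the bundle map $X\mapsto X+\sum\omega_a(X)K_a$. Explicitly,
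$$G[\omega]=G+2\sum_aK_a^\flat\,\omega_a+\sum_{a,b}G(K_a,K_b)\,\omega_a\omega_b.\tag{1.1}$$
The bundle map is unipotent, so $G[\omega]$ and $G$ have the same volume element. For $\chi\in\mathbf Z^2$ put $\omega_\chi=\chi_1\omega_1+\chi_2\omega_2$.

The next lemma is Schueth's formulation [S3] of Gordon's torus method [G2, G3].

**Lemma 1.2.** *Let $G$ be a $T$-invariant metric on a closed manifold, and let $\omega,\omega'$ be pairs of basic forms. Suppose that for each $\chi\in\mathbf Z^2$ some isometry $\psi_\chi$ of $G$ commutes with $T$ and satisfies $\psi_\chi^*\omega_\chi=\omega'_\chi$. Then $G[\omega]$ and $G[\omega']$ are isospectral.*

*Proof.* Both Laplacians preserve the decomposition of $L^2$ into the spaces $\{f:K_af=i\chi_af\}$. On such a space the Dirichlet form of $G[\omega]$ is $\int|df-if\omega_\chi|_G^2\,dv_G$. The unitary map $\psi_\chi^*$ carries it to the Dirichlet form of $G[\omega']$. ∎

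**Definition 1.3.** A *test datum in dimension $d$* is a triple $\mathcal D=(G,\eta,\eta')$, where $G$ is a $T$-invariant metric on $\mathbf R^d\times T$ and $\eta,\eta'$ are compactly supported 1-forms on $\mathbf R^d$. Set
$$\Omega_{\mathcal D}(I)=D^2I_G(K_1^\flat\eta',K_2^\flat\eta)-D^2I_G(K_1^\flat\eta,K_2^\flat\eta').$$
We say that $I$ satisfies the *exchange identity in dimension $d$* if $\Omega_{\mathcal D}(I)=0$ for all such $\mathcal D$.

**Theorem 1.4.** *Let $H=T\times Sp(1)^q$ act with a free orbit on a closed manifold $M$ of dimension $d+3q+2$, and let $g_*$ be an $H$-invariant metric. Let $I_1,\dots,I_q$ be curvature integrals. Suppose there are test data $\mathcal D_1,\dots,\mathcal D_q$ in dimension $d$ with $\det(\Omega_{\mathcal D_j}(I_i))\ne0$. Then every $C^\infty$ neighborhood of $g_*$ contains a smooth $q$-parameter isospectral family on which $I_1,\dots,I_q$ are coordinates.*

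*Proof.* Identify a tube about the free orbit with $\mathbf R^d\times T\times S$, where $S=Sp(1)^q$ and $H$ acts by left translations. The number $\Omega_{\mathcal D}(I)$ is unchanged by diffeomorphisms of $\mathbf R^d$, and it depends on the metric only near the supports of the forms. We may therefore assume that $\mathcal D_j=(G,\eta_j,\eta_j')$, with a single metric $G$, and that the supports for different $j$ lie in disjoint balls.

*The deformation.* View $Sp(1)$ as the unit quaternions. For $\tau\in(-1,1)^q$ put $u_j=\tau_j\mathbf i+(1-\tau_j^2)^{1/2}\mathbf j$. Define basic forms on $M$, supported in the tube, by
$$\omega^\tau_1=\sum_j\big(\langle s_j,1\rangle\eta_j+\langle s_j,\mathbf i\rangle\eta_j'\big),\qquad
\omega^\tau_2=\sum_j\big(\langle s_j,u_j\rangle\eta_j+\langle s_j,u_j\mathbf i\rangle\eta_j'\big),$$
where $s=(s_j)\in S$. Then
$$\omega^\tau_\chi=\sum_j\big(\langle s_j,c_j\rangle\eta_j+\langle s_j,c_j\mathbf i\rangle\eta'_j\big),\qquad c_j=\chi_1+\chi_2u_j .$$
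Since $|c_j|=|\chi|$ is independent of $\tau$, the forms $\omega_\chi^\tau$ for different $\tau$ differ by left translations of $S$. By Lemma 1.2, for every $H$-invariant metric $g$ on $M$ and every $t\in\mathbf R$, the spectrum of $g[t\omega^\tau]$ is independent of $\tau$. Put
$$J(g,t)=\det\Big(\frac{\partial}{\partial\tau_j}\Big|_{\tau=0}I_i\big(g[t\omega^\tau]\big)\Big).$$

*The Jacobian is not identically zero.* Let $g_\rho$ be an $H$-invariant metric equal to $G+\rho^2g_S$ near the supports of the forms, where $g_S$ is bi-invariant of volume one. There the deformed metric is $G[t\omega^\tau(s)]+\rho^2g_S$. Elsewhere it does not depend on $\tau$.

Use normal coordinates for $\rho^2g_S$ about a point $s$. As $\rho\to\infty$, the deformed metric converges to the product of $G[t\omega^\tau(s)]$ with a Euclidean metric. The convergence is uniform in $s$ and holds with all derivatives, including those in $\tau$. A Euclidean factor does not change a complete contraction. Hence, for any $I=\int Q\,dv$,
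$$\lim_{\rho\to\infty}\rho^{-3q}\frac{\partial}{\partial\tau_j}I\big(g_\rho[t\omega^\tau]\big)=\frac{\partial}{\partial\tau_j}\int_S\Psi\big(t\omega^\tau(s)\big)\,ds,\tag{1.2}$$
where $\Psi(\omega)=\int_{\mathbf R^d\times T}\big(Q(G[\omega])-Q(G)\big)\,dv_G$.

Expand the right side in $t$. The linear term averages to zero. For the quadratic term, the average of $\langle s_j,a\rangle\langle s_l,b\rangle$ is $\frac14\delta_{jl}\langle a,b\rangle$. The only inner products among $1,\mathbf i,u_j,u_j\mathbf i$ that depend on $\tau$ are $\langle\mathbf i,u_j\rangle=\tau_j$ and $\langle1,u_j\mathbf i\rangle=-\tau_j$. So at $\tau=0$ the right side of (1.2) is
$$\tfrac14t^2\Big(\Psi''\big((\eta_j',0),(0,\eta_j)\big)-\Psi''\big((\eta_j,0),(0,\eta_j')\big)\Big)+O(t^3).$$
The last sum in (1.1) contributes equally to the two Hessians. The expression therefore equals $t^2\Omega_{\mathcal D_j}(I)+O(t^3)$. Choosing first $t\neq0$ small and then $\rho$ large, we get $J(g_\rho,t)\ne0$.

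*Approaching $g_*$.* For this $\rho$, the function $(\kappa,t)\mapsto J((1-\kappa)g_*+\kappa g_\rho,t)$ is real analytic on $[0,1]\times\mathbf R$ and not identically zero. It is thus nonzero at points arbitrarily close to $(0,0)$. Apply the inverse function theorem at such a point. ∎

**Corollary 1.5.** *The heat invariants satisfy the exchange identity in every dimension.*

*Proof.* Otherwise Theorem 1.4, with $q=1$ and $M=T^d\times T\times Sp(1)$, would give an isospectral deformation that changes a heat invariant. ∎

## §2 Symbols of Curvature Integrals

**Notation 2.1.** (i) Let $L$ be a finite index set. In a real vector space with basis $\{P_j,E_j:j\in L\}$, let $V_L$ be the span of the $E_j$ and the differences $P_{ij}=P_i-P_j$.

Given Euclidean vectors $p_j,e_j$ with $\sum p_j=0$, the Gram matrix of $\sum(P_j\otimes p_j+E_j\otimes e_j)$ is an element of $S^2V_L$. An *$L$-symbol* is a polynomial function on $S^2V_L$.

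Concretely, fix $c\in L$. The $P_{jc}$ with $j\ne c$ and the $E_j$ form a basis of $V_L$. For $v$ in this basis, let $\hat v$ be the corresponding vector $p_j$ or $e_j$. An $L$-symbol is then a polynomial in the inner products $\langle\hat v,\hat w\rangle$, treated as independent variables.

(ii) For $v,w\in V_L$, let $(v\cdot w)$ denote *differentiation* in the direction $v\otimes w+w\otimes v$. These operators commute, and they are symmetric and bilinear in $v,w$. For distinct basis elements,
$$(v\cdot w)=\frac{\partial}{\partial\langle\hat v,\hat w\rangle},\qquad(v\cdot v)=2\frac{\partial}{\partial\langle\hat v,\hat v\rangle}.$$
By an *operator* we shall mean a polynomial in them. We write $z_{ij}=(E_i\cdot E_j)$, using this notation only for $i\ne j$.

(iii) The derivative with respect to $e_j$ in the direction $p_j$ is
$$\Gamma_j=\sum_v\langle p_j,\hat v\rangle(E_j\cdot v),$$
where $v$ runs over the basis. A symbol is *invariant at $j$* if $\Gamma_j$ kills it. Let $\delta_j$ be the derivation of the algebra of operators induced by the linear map that sends $P_j$ to $E_j$ and all other $P_i$ and all $E_i$ to zero. Checking on generators gives $f\Gamma_j-\Gamma_jf=\delta_jf$. Thus, if $A$ is invariant at $j$,
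$$(\delta_jf)A=-\Gamma_j(fA).\tag{2.1}$$
We shall use three consequences of (2.1):

- $fA$ is invariant at $j$ if and only if $(\delta_jf)A=0$;
- if $fA=0$, then $(\delta_jf)A=0$;
- $(\delta_jf)A$ has no constant term.

**Definition 2.2.** For $\varphi=v\wedge w\in\Lambda^2V_L$ and $a\in\{P_j,E_j\}$, put $\varphi^a=v_aw-w_av$, where $v_a$ is the coefficient of $a$ in $v$. Extend this linearly to $\Lambda^2V_L$. For $i\in L$ define
$$D_i(\varphi)=\sum_{j\in L}\Big\{(E_i\cdot P_{jc})\big[(\varphi^{P_j}\cdot P_{ij})-(\varphi^{E_j}\cdot E_j)\big]+(E_i\cdot E_j)(\varphi^{E_j}\cdot P_{ij})\Big\}.\tag{2.2}$$
The square brackets sum to zero, so (2.2) is independent of $c$.

We regard $D(\varphi)=(D_i(\varphi))_i$ and $C^j=((E_i\cdot E_j))_i$ as columns of a matrix whose rows are indexed by $L$. A symbol $A$ satisfies the *exchange equations* if
$$(\alpha_i\alpha'_l-\alpha_l\alpha'_i)A=0\tag{2.3}$$
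for all rows $i\ne l$ and all columns $\alpha,\alpha'$ chosen from the $D(\varphi)$ and the $C^j$ with $j\notin\{i,l\}$.

We record one special case of (2.2). For $b\ne j$,
$$D_i(E_j\wedge P_{bj})=\beta^b_{ij}+(E_i\cdot E_j)(P_{bj}\cdot P_{ij}),\qquad\text{where }\ \beta^b_{ij}=(E_i\cdot P_{bj})(E_j\cdot P_{bi}).\tag{2.4}$$

Now let $I$ be a curvature integral of order $2k$. At a Euclidean metric, the integrand of $D^mI(h_1,\dots,h_m)$ is a combination of complete contractions of partial derivatives of the $h_j$, with coefficients independent of the dimension. Substituting
$$h_j=e^{\langle p_j,x\rangle}e_j\otimes e_j,\qquad\textstyle\sum p_j=0,$$
gives a $\{1,\dots,m\}$-symbol $A_m$. It is symmetric in the indices, quadratic in each $e_j$, and of total degree $2k$ in the $p_j$. Integration by parts does not change it.

Let $\mathcal E$ be the gradient of $I$, so that $DI_G(h)=\int\langle\mathcal E(G),h\rangle\,dv_G$. At a flat metric, the derivatives of $\mathcal E$ of order less than $m$ vanish if and only if $A_1,\dots,A_m$ vanish.

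**Lemma 2.3.** *If $I\ne0$ has order $2k\ge2$, there is a least $m$ with $A_m\ne0$, and $2\le m\le k+1$. This* leading symbol *$A_m$ is invariant at every index.*

*Proof.* At the center of normal coordinates, $\mathcal E$ is a polynomial in the derivatives of the metric of order at least two, and each monomial has total order $2k$. This polynomial has no constant term, so $A_1=0$, and its degree is at most $k$. If $A_2,\dots,A_{k+1}$ vanished, then $\mathcal E$ would vanish in all dimensions. In that case $I(M\times S^1)=I(M)\operatorname{length}(S^1)$ would be independent of the length, and so $I=0$.

For the last assertion, differentiate the identity $DI_G(\mathcal L_XG)=0$ with respect to $G$, $m-1$ times, at the Euclidean metric. Variations of order less than $m$ vanish, so $D^mI(\mathcal L_XG,h_2,\dots,h_m)=0$. This says that $\Gamma_1A_m=0$. ∎

**Proposition 2.4.** *Let $I\neq0$ have order $2k\ge2$ and satisfy the exchange identity in some dimension $d\ge2k+5$. Then its leading symbol satisfies the exchange equations.*

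The proof is in the Appendix.

**Example 2.5.** We solve the equations for $m=2$. Put $p=p_1$, $s=|p|^2$, $y_i=\langle e_i,p\rangle$ and $x=\langle e_1,e_2\rangle$. For $p\ne0$, a symbol that is quadratic in each $e_i$ and invariant at both indices defines an $O(p^\perp)$-invariant bilinear form on $S^2(p^\perp)$. If its degree in $p$ is $2k$, it is therefore
$$A=s^{k-2}\Big[a\,(y_1^2-s|e_1|^2)(y_2^2-s|e_2|^2)+b\,(sx-y_1y_2)^2\Big]$$
for constants $a,b$. By (2.4), the exchange equation for $D(E_1\wedge P_{21})$ and $D(E_2\wedge P_{12})$ is
$$\partial_{y_1}^2\partial_{y_2}^2A=4\,\partial_x^2\partial_s^2A .$$
It reads $4(a+b)=8k(k-1)b$, that is,
$$a=(2k^2-2k-1)\,b.\tag{2.5}$$
So the solutions form a space of dimension at most one.

This gives a check on the equations. For $k\ge2$, the two terms of $A$ correspond to $\int|\nabla^{k-2}\operatorname{scal}|^2$ and $\int|\nabla^{k-2}R|^2$. Modulo cubic terms, the latter equals $\int(4|\nabla^{k-2}\operatorname{Ric}|^2-|\nabla^{k-2}\operatorname{scal}|^2)$. Thus (2.5) selects
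$$\int\Big((k^2-k-1)|\nabla^{k-2}\operatorname{scal}|^2+2|\nabla^{k-2}\operatorname{Ric}|^2\Big),$$
which, up to a constant, is Gilkey's formula [Gi2] for the quadratic part of $a_k$.

## §3 Solution of the Exchange Equations

**Theorem 3.1.** *Suppose $|L|\ge3$. Let $A$ be an $L$-symbol that is quadratic in each $e_j$, is invariant at every index, and satisfies the exchange equations. Then $A=0$.*

We shall let one of the $p_j$ tend to zero. We first describe the effect on symbols and operators.

**3.2 Remarks and Notation.** (i) Fix $r\in L$ and $c\in L'=L\setminus\{r\}$. Write $V=V_{L'}$, $P=P_{rc}$, $E=E_r$, $p=p_r$, $e=e_r$ and $\delta=\delta_r$. For $i\in L'$ and $v,w\in V$ put
$$N=(P\cdot P),\quad\pi_i=(E_i\cdot P),\quad\lambda_i=(E_i\cdot E),\quad W(v,w)=(E\cdot v)(P\cdot w)-(E\cdot w)(P\cdot v).$$
Then $\delta N=2(E\cdot P)$, $\delta(P\cdot v)=(E\cdot v)$, and in particular $\delta\pi_i=\lambda_i$.

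(ii) For a symbol $A\ne0$, let $A^\circ$ be its nonzero part of lowest degree in $p$, with $p_c$ eliminated. If an operator kills $A$, then its part of highest degree in $P$ kills $A^\circ$. If $A$ is invariant at $r$, so is $A^\circ$.

(iii) By (2.2) and (2.4), the parts of highest degree of the columns are as follows, for $v,w\in V$.

| $\varphi$ | $D_r(\varphi)$ | $D_i(\varphi)$, $i\in L'$ |
|---|---|---|
| $v\wedge w$ | $W(v,w)$ | degree zero |
| $v\wedge P$ | $N(E\cdot v)$ | $(P\cdot v)\pi_i$ |
| $P\wedge E$ | $(E\cdot P)^2$ | $N\lambda_i$ |

In the first line, $D_i(\varphi)$ is exactly the operator (2.2) for the index set $L'$. For the second line, use (2.4) when $v=E_j$. When $v=P_{bc}$, formula (2.2) gives $D_r(v\wedge P)=(E\cdot P_{bc})(P_{rb}\cdot P_{rc})$, and only the term $j=r$ contributes in degree two to $D_i(v\wedge P)$.

(iv) Suppose $A$ is invariant at every $j\in L'$. Let $O$ be a monomial in the $z_{ij},\lambda_i,\pi_i$ with $i,j\in L'$, and suppose that all $\lambda_i$ and $\pi_i$ kill $B=OA^\circ$. Then $B$ is a polynomial in
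$$\langle p,p\rangle,\quad\langle e,p\rangle,\quad\langle e,e\rangle,\quad\langle p,p_j\rangle,\quad\langle e,p_j\rangle\qquad(j\in L'\setminus\{c\}),$$
with coefficients that are $L'$-symbols. We call them the *descendants* of $B$. An operator formed from $V$ that kills $B$ kills its descendants.

The descendants are invariant at each $j\in L'$. Indeed, the part of $\Gamma_j$ that preserves the degree in $p$ is
$$\Gamma_j'+\langle p_j,p\rangle\pi_j+\langle p_j,e\rangle\lambda_j,$$
where $\Gamma'_j$ is the corresponding derivative for $L'$, and now $\sum_{L'}p_j=0$. This part kills $A^\circ$ and commutes with $O$. Hence $\Gamma'_jB=0$.

**Lemma 3.3.** *Let $B$ be invariant at $r$ and homogeneous of degree one or two in $e$. Each of the following implies $B=0$:*

(a) *$B$ is killed by $W(v,w)$, $N(E\cdot v)$ and $(E\cdot P)^2$ for all $v,w\in V$;*

(b) *$B$ is killed by all $D_r(\varphi)$.*

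*Proof.* Assume (a), and suppose first that the degree is one. Write $B=b_0\langle e,p\rangle+\sum b_v\langle e,\hat v\rangle$, where $v$ runs over the basis of $V$, and put $x_v=\langle p,\hat v\rangle$. Invariance says that $b_0|p|^2+\sum b_vx_v=0$. The $b_v$ are independent of $|p|^2$, because $N(E\cdot v)B=0$. Hence $b_0=0$ and $\sum b_vx_v=0$.

The equations $W(v,w)B=0$ give $\partial b_v/\partial x_w=\partial b_w/\partial x_v$. Differentiating $\sum b_vx_v=0$ with respect to $x_w$ therefore yields
$$\Big(1+\sum_vx_v\frac{\partial}{\partial x_v}\Big)b_w=0.$$
Since $b_w$ is a polynomial, it vanishes.

If the degree is two, the case just treated gives $(E\cdot v)B=0$ for all $v\in V$. Thus $B=a\langle e,p\rangle^2+b\langle e,e\rangle$. The equation $(E\cdot P)^2B=0$ gives $a=0$, and invariance then gives $b=0$.

Finally, if $B\ne0$ satisfied (b), then $B^\circ$ would satisfy (a) by 3.2(iii). ∎

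**Lemma 3.4.** *Suppose $|L|\ge2$. Let $B$ be an $L$-symbol, invariant at every index and homogeneous of degree $n_j\in\{0,1,2\}$ in $e_j$, with $n_j=0$ for at most one $j$. If $B$ is killed by all $z_{ij}$, and by all $\beta^b_{ij}$ with $b\notin\{i,j\}$ (allowing $i=j$), then $B=0$.*

*Proof.* We use induction on $|L|$. Suppose $B\ne0$, and choose $r$ with $n_r>0$. The symbol $B^\circ$ is killed by the $\lambda_i$ and by $\beta^c_{rr}=(E\cdot P)^2$. If $|L|=2$, then $V=\mathbf RE_c$, and Lemma 3.3(a) gives a contradiction.

Let $|L|\ge3$ and $j\in L'$. For $b\in L'\setminus\{j\}$, the highest part of $\beta^b_{rj}$ is $-(E\cdot P_{bj})\pi_j$. So $\pi_jB^\circ$ is killed by $(E\cdot v)$ for every $v\in V$, and by $(E\cdot P)^2$. It is invariant at $r$, since $\delta\pi_j=\lambda_j$ kills $B^\circ$. Lemma 3.3(a) gives $\pi_jB^\circ=0$.

Thus 3.2(iv) applies with $O=1$. A nonzero descendant of $B^\circ$ satisfies the hypotheses for $L'$, contrary to the inductive assumption. ∎

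**Lemma 3.5.** *Let $A\ne0$ satisfy the hypotheses of Theorem 3.1, and fix $r\in L$. All indices below lie in $L'$.*

(a) *$z_{ij}\lambda_lA^\circ=0$.*

(b) *There is a monomial $O$ in the $\lambda_i$ and $\pi_i$, with at most two factors $\lambda$ and at most one factor $\pi$, such that $OA^\circ$ is nonzero and is killed by all $z_{ij}$, $\lambda_i$ and $\pi_i$.*

*Proof.* Write $f\equiv f'$ if $(f-f')A^\circ=0$. We take highest parts in (2.3), using the table in 3.2(iii).

For $i\ne j$, the rows $r,i$ and the column $C^j$, paired with each line of the table, give
$$W(v,w)z_{ij}\equiv0,\qquad N(E\cdot v)z_{ij}\equiv(P\cdot v)\pi_i\lambda_j,\qquad(E\cdot P)^2z_{ij}\equiv N\lambda_i\lambda_j.\tag{3.1}$$
For any $i,j$, the same rows and the column $D(E_j\wedge P)$ give
$$W(v,w)\pi_i\pi_j\equiv0,\qquad N(E\cdot v)\pi_i\pi_j\equiv N(P\cdot v)\pi_i\lambda_j,\qquad(E\cdot P)^2\pi_i\pi_j\equiv N^2\lambda_i\lambda_j.\tag{3.2}$$
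The rows $i,l$ and the columns $D(v\wedge P)$, $C^r$ give
$$(P\cdot v)\pi_i\lambda_l\equiv(P\cdot v)\pi_l\lambda_i,\tag{3.3}$$
which is trivially true for $i=l$ as well.

(a) Put $Z=z_{ij}\lambda_l$, so that $\delta Z=0$. Applying $\delta$ to the middle relation of (3.1) with $v=E_l$, we get
$$2(E\cdot P)Z\equiv(\lambda_l\pi_i+\pi_l\lambda_i)\lambda_j.$$
Multiply by $(P\cdot v)$, and use (3.3) and then (3.1). This gives the first of the following relations; the second is the first relation of (3.1) multiplied by $\lambda_l$:
$$Z(P\cdot v)\,\delta N\equiv2Z(E\cdot v)N,\qquad Z(P\cdot v)\,\delta(P\cdot w)\equiv Z(E\cdot v)(P\cdot w).$$

Let $f$ be a monomial in $N$, the $(P\cdot w)$ and the $(w\cdot w')$, with $w,w'\in V$, and let $\nu$ be its degree in $P$. By the Leibniz rule,
$$\delta\big(Z(P\cdot v)f\big)\equiv(1+\nu)\,Z(E\cdot v)f.$$
By (2.1), the polynomial $fZ(E\cdot v)A^\circ$ has no constant term. But $Z(E\cdot v)A^\circ$ is independent of $e$, so these constant terms are all its Taylor coefficients. Thus $(E\cdot v)ZA^\circ=0$ for every $v\in V$.

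It follows that $ZA^\circ=b_0\langle e,p\rangle$, with $b_0$ independent of $e$. Since $ZA^\circ$ is invariant at $r$, it is zero.

(b) Give $z_{ij}$ weight two, and give $\lambda_i$ and $\pi_i$ weight one. Among the monomials in these operators that do not kill $A^\circ$, consider those of greatest weight, and among them choose $O$ with the most factors $\lambda$. Then $OA^\circ$ is killed by all $z_{ij},\lambda_i,\pi_i$. There are at most two factors $\lambda$, because $A^\circ$ is quadratic in $e$. It remains to show that $O$ is divisible by no $z_{ij}$ and no $\pi_i\pi_j$.

Suppose $O$ has a factor $\lambda_l$. Part (a) excludes $z_{ij}$. If $i\ne l$, then (3.1) and (a) give $\pi_j\pi_i\lambda_l\equiv N\lambda_jz_{il}\equiv0$. The case $j\ne l$ is the same. Finally, $\pi_l^2\lambda_l\equiv0$ because $A^\circ$ is quadratic in $e_l$.

Suppose $O$ has no factor $\lambda$. Then every monomial of the same weight that contains a factor $\lambda$ kills $A^\circ$. In particular $\delta O\equiv0$, so $OA^\circ$ is invariant at $r$. If $z_{ij}$ or $\pi_i\pi_j$ divided $O$, then (3.1) or (3.2) would show that $OA^\circ$ satisfies Lemma 3.3(a). This contradicts $OA^\circ\ne0$. ∎

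*Proof of Theorem 3.1.* Suppose $A\ne0$. Take $O$ as in Lemma 3.5, and let $B$ be a nonzero descendant of $OA^\circ$. It is an $L'$-symbol, invariant at every index and killed by the $z_{ij}$. It satisfies (2.3) for the columns $D(\varphi)$ with $\varphi\in\Lambda^2V$. Its degree $n_j$ in $e_j$ is two minus the number of factors $\lambda_j,\pi_j$ in $O$. Since $O$ has at most three factors, at most one $n_j$ is zero.

We claim that $\beta^b_{ij}B=0$ whenever $i,j,b\in L'$ and $b\notin\{i,j\}$. Put $\psi=E_j\wedge P_{bj}$. By (2.4),
$$D_b(\psi)=z_{bj}(P_{bj}\cdot P_{bj}),\qquad D_i(\psi)B=\beta^b_{ij}B .$$

First let $n_b>0$. Since $D_b(\psi)B=0$, the exchange equations in rows $i,b$ give $D_b(\varphi)\beta^b_{ij}B=0$ for every $\varphi\in\Lambda^2V$. Moreover, $\beta^b_{ij}B$ is invariant at $b$, because each term of $\delta_b\beta^b_{ij}$ contains $z_{ib}$ or $z_{jb}$. The claim follows from Lemma 3.3(b), applied to the set $L'$ and the index $b$.

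Now let $n_b=0$. As $O$ has at most one factor $\pi$, it is divisible by $\lambda_b$. The exchange equation for $A$ in rows $i,b$ and columns $D(\psi),C^r$ does not involve $P$. Therefore
$$D_i(\psi)\lambda_bA^\circ=(P_{bj}\cdot P_{bj})z_{bj}\lambda_iA^\circ=0,$$
by Lemma 3.5(a). So $D_i(\psi)$ kills $OA^\circ$, and hence $B$. This proves the claim.

Since $|L'|\ge2$, Lemma 3.4 now gives $B=0$, a contradiction. ∎

## §4 Audible Curvature Integrals

**Proposition 4.1.** *Let $d\ge2k+5$. A curvature integral of order at most $2k$ satisfies the exchange identity in dimension $d$ if and only if it is a linear combination of $a_0,\dots,a_k$.*

*Proof.* One direction is Corollary 1.5. For the other, note that if $I$ has order $2j$, then replacing $G$ by $t^2G$ multiplies $\Omega_{\mathcal D}(I)$ by $t^{d+2-2j}$. The exchange identity therefore holds for each order separately. In order zero there is only the volume.

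For $1\le j\le k$, let $\mathcal X_j$ be the space of curvature integrals of order $2j$ that satisfy the identity. By Lemma 2.3, Proposition 2.4 and Theorem 3.1, the leading symbol of a nonzero element of $\mathcal X_j$ is $A_2$. So the linear map $I\mapsto A_2$ is injective on $\mathcal X_j$, and Example 2.5 gives $\dim\mathcal X_j\le1$.

Finally, $a_j$ belongs to $\mathcal X_j$, and it is nonzero because $a_j(S^3)=\operatorname{vol}(S^3)/j!$ for the unit sphere. ∎

*Proof of Theorem 0.2.* Put $d=n-3q-2$, so that $d\ge2k+5$. By Proposition 4.1, the linear functionals $\Omega_{\mathcal D}$ have trivial common kernel on the span of $I_1,\dots,I_q$. We can therefore choose test data with $\det(\Omega_{\mathcal D_j}(I_i))\ne0$. The group $T\times Sp(1)^q$ acts isometrically, with a free orbit, on the round sphere
$$S^n\subset\mathbf C^2\oplus\mathbf H^q\oplus\mathbf R^{n-4q-3}.$$
Now apply Theorem 1.4. ∎

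*Proof of Theorem 0.1.* Clearly (c) implies (a), and (a) implies (b). If (c) fails, then Theorem 0.2 with $q=1$ shows that (b) fails. ∎

**Example 4.2.** Let $I\ne0$ have order at most $2k$, and suppose every term of its integrand has at least three curvature factors. Then $A_2=0$ in each order, whereas every $a_j$ with $j\ge1$ has $A_2\ne0$. So $I$ is inaudible in all dimensions $n\ge2k+10$.

This applies to $\int|U|^4$ for every nonzero tensor field $U$ formed from the curvature and its derivatives by products and contractions, with no constant term. Hence, in high dimensions, the distribution of values of $|U|$ is never audible.

**Example 4.3.** The Lipschitz–Killing curvature of order four is a multiple of $\int(|R|^2-4|\operatorname{Ric}|^2+\operatorname{scal}^2)$, which is not proportional to $a_2$. Those of higher order fall under Example 4.2. Thus, for every $k\ge2$, the Lipschitz–Killing curvature of order $2k$ is inaudible in dimensions $n\ge2k+10$.

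**4.4 Remarks.** (i) The proof of Theorem 0.2 applies near every invariant metric on any closed manifold of dimension at least $2k+3q+7$ on which $T\times Sp(1)^q$ acts with a free orbit.

(ii) We do not know whether (a) implies (c) in Theorem 0.1 when $n<2k+10$, with equality understood on $n$-manifolds only. Our bound is not claimed to be sharp, but torus actions cannot remove it altogether. In dimension $n$, the Gram determinant of the gradients of $n$ scalar curvature invariants vanishes on every connected manifold with a nonzero Killing field.

## Appendix

*Proof of Proposition 2.4.* Let $A=A_m$ be the leading symbol. By Lemma 2.3, $d\ge2m+3$. Since $A$ is symmetric, it suffices to treat rows $1,2$. We take $c=2$ in Notation 2.1.

*Step 1: flat test metrics.* Let $F,F'$ be skew-symmetric maps of $\mathbf R^d$ with $FF'=F'F=0$. On $\mathbf R^d\times T$, with coordinates $(y,\theta,\theta')$, consider the $T$-invariant metric
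$$G_0=|dy+\varepsilon Fy\,d\theta+\varepsilon'F'y\,d\theta'|^2+d\theta^2+d\theta'^2 .$$
It is Euclidean in the local coordinates $(x,\theta,\theta')$, where $x=\exp(\varepsilon\theta F+\varepsilon'\theta'F')y$. In these coordinates,
$$K_1^\flat=d\theta+\varepsilon\langle Fx,dx\rangle,\qquad K_2^\flat=d\theta'+\varepsilon'\langle F'x,dx\rangle,$$
and $y=x-\varepsilon\theta Fx-\varepsilon'\theta'F'x$ modulo $\varepsilon^2$ and $\varepsilon'^2$.

Apply the exchange identity to $G_0+\sum_{j\ge3}t_jh_j$, with the $h_j$ invariant under $T$ and compactly supported, and differentiate once in each $t_j$ at zero. Terms in which some $K_a^\flat$ is differentiated involve variations of $I$ of order less than $m$. They vanish because $G_0$ is flat.

Write $\mathcal S(h_1,\dots,h_m)=\langle D^{m-1}\mathcal E_{G_0}(h_1,h_3,\dots,h_m),h_2\rangle$. We obtain
$$\mathcal S(K_1^\flat\eta,K_2^\flat\eta',h_3,\dots,h_m)=\mathcal S(K_2^\flat\eta,K_1^\flat\eta',h_3,\dots,h_m),\tag{A.1}$$
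at first after integration. Both sides are $T$-invariant, and $\eta'$ is arbitrary and undifferentiated. So (A.1) holds pointwise, and by locality the restrictions on supports may be dropped. We evaluate it at the origin.

*Step 2: a formula for $\mathcal S$.* Attach a variable $Z_v\in\mathbf R^{d+2}$ to each basis element $v$ of $V_L$, and write
$$Z_{P_{j2}}=(X_j,\theta_j,\theta_j'),\qquad Z_{E_j}=(Y_j,\vartheta_j,\vartheta_j'),\qquad Z_{P_{22}}=0 .$$
Let $\mathbb E$ be the formal centered Gaussian expectation with $\mathbb E(Z_v^aZ_w^b)=\delta^{ab}(v\cdot w)$. It is defined on monomials by summing over pairings, and takes values in the commutative algebra of operators. Put $\mu(f)=(fA)(0)$. Then
$$\mathcal S(h_1,\dots,h_m)(0)=2^{-m}\,\mu\,\mathbb E\prod_jh_j|_{Z_{P_{j2}}}(Z_{E_j},Z_{E_j}).\tag{A.2}$$
Here the $h_j$ are replaced by their Taylor series, of which only finitely many terms contribute.

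To verify (A.2), let $\Phi_0=\sum_v\langle\hat v,Z_v\rangle$. Then
$$\mathbb Ee^{\Phi_0}=\exp\Big(\tfrac12\sum_{v,w}\langle\hat v,\hat w\rangle(v\cdot w)\Big),$$
so Taylor's formula gives, for every operator $f$,
$$\mu(f\,\mathbb Ee^{\Phi_0})=(fA)(p,e).\tag{A.3}$$
Also, $\mu\mathbb E$ kills every monomial that is not quadratic in each $Z_{E_j}$. Thus (A.3) with $f=1$ proves (A.2) for exponential fields as in §2, with $p_j,e_j\in\mathbf R^{d+2}$. These span all finite jets.

*Step 3: evaluation.* Choose the $2m-1$ vectors $\hat v$ linearly independent in $\mathbf R^d$. Let $\varphi=v\wedge w$ and $\varphi'=v'\wedge w'$. Choose $\xi,\zeta,\xi',\zeta'\in\mathbf R^d$ whose inner products with these $2m-1$ vectors are the coordinates of $v,w,v',w'$, respectively. At least four dimensions remain, so we can make $\xi,\zeta,\xi',\zeta'$ mutually orthogonal by adding components perpendicular to all the $\hat v$.

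Put $Fx=\langle\zeta,x\rangle\xi-\langle\xi,x\rangle\zeta$, and define $F'$ in the same way. Then $FF'=F'F=0$.

Let $\kappa_j=\vartheta_j+\varepsilon\langle FX_j,Y_j\rangle$ and $\kappa'_j=\vartheta'_j+\varepsilon'\langle F'X_j,Y_j\rangle$ be the values of $K_1^\flat$ and $K_2^\flat$ at the point $Z_{P_{j2}}$ on the vector $Z_{E_j}$. Let $\Phi$ be the sum over $j$ of the corresponding values of $\langle p_j,y\rangle+\langle e_j,dy\rangle$. Modulo $\varepsilon^2$ and $\varepsilon'^2$,
$$\Phi=\Phi_0-\varepsilon\Phi_1-\varepsilon'\Phi_1',\qquad
\Phi_1=\sum_j\big(\theta_j\langle p_j,FX_j\rangle+\theta_j\langle e_j,FY_j\rangle+\vartheta_j\langle e_j,FX_j\rangle\big),$$
where $\Phi_1'$ is the same expression in $F',\theta',\vartheta'$.

Tensors built from $y$, $dy$, $K_1^\flat$ and $K_2^\flat$ are $T$-invariant. So (A.1) and (A.2) give
$$\mu\mathbb E(e^\Phi\kappa_1\kappa_2'\,\Theta)=\mu\mathbb E(e^\Phi\kappa_2\kappa_1'\,\Theta)\tag{A.4}$$
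for $\Theta=1$, for $\Theta=\kappa'_j$, and for $\Theta=\kappa_j\kappa_l'$, where $j,l\ge3$.

Set $U_i=\langle Y_i,FX_i\rangle-\vartheta_i\Phi_1$, and define $U_i'$ similarly. The coefficient of $\varepsilon\varepsilon'$ in $e^\Phi\kappa_i\kappa_l'$ is $e^{\Phi_0}U_iU_l'$.

In a Gaussian expectation, the factor $e^{\Phi_0}$ can be taken outside as $\mathbb Ee^{\Phi_0}$, provided each $Z_a$ is shifted by $\bar Z_a=\sum_b(a\cdot b)\hat b$. After the shift, all pairings of $\mathbf R^d$-components vanish. Within $U_i$ or $U_l'$ this is because $F$ and $F'$ are traceless, and between them it is because $FF'=F'F=0$. The remaining pairings replace $\vartheta_i\theta_j$ by $(E_i\cdot P_{j2})$ and $\vartheta_i\vartheta_j$ by $(E_i\cdot E_j)$, and likewise for the primed variables.

Since $\langle\hat a,F\bar Z_b\rangle=(\varphi^a\cdot b)$, the factor $U_i$ becomes
$$\sum_j\Big\{(E_i\cdot P_{j2})\big[(\varphi^{P_j}\cdot P_{ij})-(\varphi^{E_j}\cdot E_j)\big]+(E_i\cdot E_j)(\varphi^{E_j}\cdot P_{ij})\Big\}=D_i(\varphi),$$
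and $U_l'$ becomes $D_l(\varphi')$. By (A.3), the coefficient of $\varepsilon\varepsilon'$ in (A.4) for $\Theta=1$ is therefore
$$D_1(\varphi)D_2(\varphi')A=D_2(\varphi)D_1(\varphi')A .$$
In the same way, the coefficient of $\varepsilon$ at $\varepsilon'=0$ for $\Theta=\kappa_j'$, and the constant coefficient for $\Theta=\kappa_j\kappa'_l$, give
$$D_1(\varphi)z_{2j}A=D_2(\varphi)z_{1j}A,\qquad z_{1j}z_{2l}A=z_{2j}z_{1l}A .$$

These polynomial identities hold on the open set of positive definite Gram matrices, hence everywhere. By linearity they hold for all $\varphi,\varphi'\in\Lambda^2V_L$. They are the equations (2.3). ∎
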